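\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\fD}{\mathfrak D}
\newcommand{\rS}{\mathrm S}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}

\begin{document}

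\title[A converse to Mumford's theorem]{Rational equivalence on moduli spaces of sheaves on K3 surfaces and a converse to Mumford's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every rational equivalence between two points of a moduli space of twisted sheaves on a K3 surface lies on a smooth Lagrangian family of rational equivalences, and we determine the Zariski closure of the set of tangent spaces of these families. In particular, two algebraic points are rationally equivalent if and only if a local symplectic correspondence preserving the classes of points takes one to the other. We deduce a Belyi-type characterization of algebraic points and a universal filtration for twisted K3 categories.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a complex projective K3 surface and $\alpha$ a Brauer class on $S$. Throughout the paper, a \emph{moduli space} is a smooth projective moduli space $M$ of stable $\alpha$-twisted sheaves on $S$. It is an irreducible holomorphic symplectic (IHS) variety, of dimension $2n$ say. Examples are $S$ and its Hilbert schemes. Up to isomorphism one obtains in this way every projective IHS variety of $K3^{[n]}$-type whose algebraic Mukai lattice is isotropic, hence all those of Picard number at least four, see \cite[Proposition 4.1]{H2}, \cite{BM1,BM2}.

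We are interested in the relation
\[
R=\{(x,y)\in M\times M\mid [x]=[y]\text{ in }\CH_0(M)\}.
\]
It is a countable union of subvarieties. By Mumford's theorem \cite{Mum}, these are isotropic for the difference of the two symplectic forms, so they have dimension at most $2n$. The fibres $O_x$ of $R\to M$ are the orbits whose dimensions define the Beauville--Voisin filtration \cite{V2}.

Much is known about large orbits. Voisin \cite{V1} described O'Grady's filtration \cite{OG} by the dimensions of orbits in symmetric products of $S$. Shen, Yin and Zhao \cite{SYZ} constructed large orbits in untwisted moduli spaces, Marian and Zhao \cite{MZ} described $R$ by Chern classes, and the twisted case is studied in \cite{CLZZ,Maz}. Shen and Yin \cite{SY} proposed that a single filtration on the Grothendieck group of a K3 category governs all its moduli spaces. They tested this on cubic fourfolds, and Zhang \cite{Z} did so on Gushel--Mukai fourfolds.

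These works produce \emph{some} large family of equivalent points. It is natural to ask what $R$ looks like near a \emph{given} equivalence. A priori such an equivalence could be an isolated accident. Our first result says that Mumford's theorem is essentially the only constraint. Let $k\subset\CC$ be the smallest algebraically closed field of definition of $S$. It is also a field of definition of $M$ and of all components of $R$.

\begin{theorem}\label{main1}
Let $(x,y)\in R$, and let $W\subset M\times M$ be the smallest subvariety defined over $k$ that contains $(x,y)$. There are a smooth $k$-variety $U$ of dimension $2n$, an unramified morphism $U\to M\times M$ with image in $R$, and a point $u\in U(\CC)$ over $(x,y)$. The tangent spaces $T_uU$ so obtained are Zariski dense among the Lagrangian subspaces containing $T_{(x,y)}W$. In particular, every irreducible component of $R$ is Lagrangian.
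\end{theorem}

A \emph{local equivalence} of $M$ is a pair of \'etale morphisms $p,q\colon U\to M$ of complex varieties with $[p(u)]=[q(u)]$ for all $u$. It is automatically symplectic, and we say that it takes $p(u)$ to $q(u)$.

\begin{theorem}\label{main2}
\begin{enumerate}
\item Two points $x,y\in M(k)$ are rationally equivalent if and only if some local equivalence takes $x$ to $y$. In that case the differentials of these local equivalences are Zariski dense among the symplectic isomorphisms $T_xM\to T_yM$. The first assertion also holds for $x,y\in M(\CC)$ whenever $k(x)$ and $k(y)$ have the same algebraic closure.
\item An irreducible subvariety of $M$ is defined over $k$ if and only if it is the closure of the image of a component of the fixed locus $\{p=q\}$ of a local equivalence.
\end{enumerate}
\end{theorem}

Thus, for a K3 surface over $\overline\QQ$, the algebraic points are exactly the isolated fixed points of local equivalences. The Bloch--Beilinson conjecture $\CH_0(S_{\overline\QQ})=\ZZ$ becomes the assertion that local equivalences act transitively on $S(\overline\QQ)$. Theorem \ref{points} below also shows that through every $k$-point of Beauville--Voisin class pass smooth branches of constant cycle curves \cite{H1}, in infinitely many directions.

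Theorem \ref{main1} is a case of a statement about arbitrary linear relations between sheaves (Theorem \ref{sheaves}). That statement also gives the filtration expected by Shen and Yin for twisted K3 categories.

\begin{theorem}\label{main3}
There is an increasing filtration $\rS_\bullet$ of $K_0(S,\alpha)$ by subsets, with $\rS_i\pm\rS_j\subset\rS_{i+j}$, having the following property. Let $E$ be a point of a $2n$-dimensional moduli space of $\alpha$-twisted sheaves of positive-dimensional support. Then all components of $O_E$ have the same dimension, and
\[
[E]\in\rS_i\iff\dim O_E\ge n-i .
\]
\end{theorem}

The idea of the proof is as follows. A rational equivalence is a zero of a section of a product of relative Jacobians of curves on $S$. The zero locus has Lagrangian expected dimension, but it may be very degenerate. Three curves through one point give another such section, which represents the zero cycle on $S$ and whose derivative is a quadratic form of rank one. Adding multiples of these sections makes the zero locus transversal, provided that the curves lie in an infinitesimally rigid configuration. We construct such configurations by ruler constructions in a linear system.

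The ruler constructions go back to von Staudt, and their use to encode fields is familiar from \cite{Mn,Pa,KLOS}. The addition of quadratic terms is modelled on the Neumann--Zagier equations \cite{NZ}. Derivations of the ground field enter as in \cite{GG}, and Lemma \ref{smooth} adapts an induction of Bass and Tate \cite{BT}.

We do not prove that constant cycle Lagrangian subvarieties exist in new cases, which is Voisin's Conjecture 0.4 in \cite{V2}. Our argument also needs curves on a K3 surface. It therefore applies to a cubic or Gushel--Mukai fourfold whose Kuznetsov component is the derived category of a twisted K3 surface, but not to a very general one.

\section{Notation}

The following conventions are used throughout.
\begin{itemize}
\item $L$ is a very ample line bundle on $S$, and $\sigma$ is a nonzero two-form. Both are defined over $k$.
\item $o$ is the class of a point on a rational curve in $S$. Products of divisors are multiples of $o$ by \cite{BV}. We put $\overline{\CH}_0=\CH_0(S_\CC)_\QQ/\QQ o$.
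\item $K$ is an algebraically closed subfield of $\CC$ of finite transcendence degree over $k$.
\item If $x$ is a $K$-point of a $k$-variety, a derivation $\delta\in\Der_k(K)$ defines a tangent vector $\delta(x)$. These vectors span the tangent space $D_x$ of the $k$-Zariski closure of $x$. If $K$ is the algebraic closure of $k(x)$, then $\delta\mapsto\delta(x)$ is injective.
\item $\LG_D$ is the irreducible variety of Lagrangian subspaces containing a given isotropic subspace $D$.
\end{itemize}

\section{Preliminaries}

\subsection{The field $k$}
The field $k$ is the algebraic closure of the residue field of $(S,L)$ in the moduli stack of polarized K3 surfaces over $\QQ$. Hence the Kodaira--Spencer map on derivations of $k$ is injective. This means:
\begin{equation}\label{KS}
\text{a derivation of $K$ that extends to $\cO_{S_K}$ vanishes on $k$.}
\end{equation}
All line bundles and Brauer classes on $S_\CC$ are defined over $k$.

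\subsection{Zero-cycles and two-forms}
A \emph{family} is a smooth $k$-variety or algebraic space $N$ with a map $c\colon N(\CC)\to\overline{\CH}_0$ that is induced, \'etale locally, by a class in $\CH^2(N\times S)_\QQ$. This class sends $\sigma$ to a two-form $\Omega$ on $N$. By Mumford's theorem \cite[Proposition 10.24]{V3}, $\Omega$ depends only on $c$ and commutes with pull-back. The set $c^{-1}(0)$ is a countable union of closed $k$-subvarieties, and they are isotropic. In particular, $D_x$ is isotropic if $c(x)=0$.

The family is \emph{symplectic} if $\Omega$ is nondegenerate. On a product of families we add the maps $c$, and $N^-$ denotes $(N,-c)$.

\begin{definition}
Let $N$ be symplectic and $c(x)=0$. A \emph{branch} through $x$ is an unramified $k$-morphism $U\to N$ together with a point $u\in U(\CC)$ over $x$, where $U$ is smooth, $2\dim U=\dim N$ and $c=0$ on $U$. Then $T_uU\in\LG_{D_x}$. We call $x$ \emph{flexible} if the tangent spaces of the branches through $x$ are Zariski dense in $\LG_{D_x}$.
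\end{definition}

We will use an elementary fact:
\begin{equation}\label{avoid}
\text{if $I$ is isotropic and $I\cap D=0$, then $\Lambda\cap I=0$ for general $\Lambda\in\LG_D$.}
\end{equation}
Indeed, $\Lambda\cap I$ lies in $I\cap D^\perp$, which embeds in $D^\perp/D$ as an isotropic subspace.

A \emph{reduction} from a symplectic family $N$ to a symplectic family $N'$ consists of a smooth $Z$, an unramified map $i\colon Z\to N$ and a smooth map $p\colon Z\to N'$, such that $c\circ i=c\circ p$ and $2\dim Z=\dim N+\dim N'$.

\begin{lemma}\label{reduction}
Consider a reduction and a point $x'\in N'(\CC)$ with $c(x')=0$. Let $K$ be the algebraic closure of $k(x')$, and let $z\in Z(K)$ lie over $x'$. If $x=i(z)$ is flexible, so is $x'$.
\end{lemma}
\begin{proof}
We have $i^*\Omega=p^*\Omega$. By the dimension condition, $T=T_zZ$ is coisotropic in $T_xN$, and $\ker dp=T^\perp$. Moreover $D_x\subset T$ maps isomorphically onto $D_{x'}$.

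If $\Lambda\in\LG_{D_x}$ meets $T^\perp$ trivially, then $dp(\Lambda\cap T)\in\LG_{D_{x'}}$. Every element of $\LG_{D_{x'}}$ arises in this way. To see this, lift it to a complement of $T^\perp$ in $T$ that contains $D_x$, and add a Lagrangian subspace of the orthogonal of this complement transversal to $T^\perp$. Finally, if $U$ is a branch with tangent space $\Lambda$, then $U\times_NZ$ is, near the given point, a branch through $x'$ with tangent space $dp(\Lambda\cap T)$.
\end{proof}

\subsection{Moduli of sheaves}\label{modsheaves}
We regard twisted sheaves as sheaves on a $\mu_r$-gerbe over $S$, whose rational Chow ring is that of $S$, and we put $c(E)=\ch_2(E)\in\overline{\CH}_0$. Tensoring by a line bundle on $S$ does not change $c(E)$.

Near a simple sheaf $E$, the moduli space $M_E$ of simple twisted sheaves is smooth of dimension $2-\chi(E,E)$. The form $\Omega$ is a nonzero multiple of Mukai's form, so $M_E$ is a symplectic family, see \cite{Muk}, \cite[Chapter 10]{HL} and \cite{Y}. Two points $E,E'$ of a moduli space $M$ are rationally equivalent if and only if $c(E)=c(E')$, by \cite{MZ} and, in the twisted case, \cite{CLZZ}.

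\subsection{Relative Jacobians}
Let $(C_a)$ be a finite collection of smooth irreducible curves on $S_K$, with repetitions allowed. Let $\cV$ be the product of the varieties of smooth curves in the linear systems $|C_a|$. We identify $N_{C_a/S}$ with $\omega_{C_a}$ by $\xi\mapsto\sigma(\,\cdot\,,\xi)$. The tangent space of $\cV$ is then
\[
H=\bigoplus_a H^0(C_a,\omega_{C_a}).
\]
The product $\cJ\to\cV$ of the relative Jacobians is a family. At the origin of the given fibre, its tangent space is $H\oplus H^\vee$, and
\begin{equation}\label{form}
\Omega\bigl((\eta,\varphi),(\eta',\varphi')\bigr)=\langle\varphi,\eta'\rangle-\langle\varphi',\eta\rangle .
\end{equation}
Indeed, $\Omega$ vanishes on the zero section and on the fibres. The mixed term is found by pulling back under $(C,p,q)\mapsto\cO_C(p-q)$ at $p=q$. Moving $p$ along $t\in T_pC$ gives the functional $\eta'\mapsto\eta'(t)$, and such functionals span $H^\vee$.

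\section{Rigid configurations of curves on $S$}

In this section everything is defined over $K$.

\subsection{Two auxiliary facts}

\begin{lemma}\label{smooth}
Rational equivalence of zero-cycles on $S$ is generated by the divisors of functions on smooth curves.
\end{lemma}
\begin{proof}
Let $f$ be a nonzero function on an integral curve $Y$. We use induction on the maximal multiplicity $m$ of $Y$, and may assume $m\ge2$.

At a singular point $p$, write $\widehat\cO_{Y,p}=K[[x]][y]/(P)$ with $P$ a Weierstrass polynomial of degree at most $m$. Every element of this ring is represented by a polynomial in $y$ of degree less than $m$. By Weierstrass preparation, every non-zero-divisor is therefore the product of a unit and of power series $h$ of multiplicity less than $m$.

For such an $h$, Bertini's theorem gives a section $s$ of a high power of $L$ that agrees with $h$ to high order at $p$, does not vanish at the other singular points of $Y$, and has divisor smooth away from $p$. Then $s/h$ is a unit in $\widehat\cO_{Y,p}$. After multiplying $f$ by powers of such sections, and of a general section of $L$ to balance degrees, we get a function that is a unit at all singular points. It is a quotient of two sections of some $L^N|_Y$ which do not vanish at these points. For $N\gg0$ they extend to sections on $S$ with smooth divisors, since their zeros on $Y$ are smooth points of $Y$.

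Hence $f=\phi|_Y$, where $\dv\phi=\sum e_jY_j$ and the $Y_j$ are reduced curves of maximal multiplicity less than $m$ that do not contain $Y$. Choose $\psi\in K(S)$ with $\dv\psi=Y+Y''-Y'$, where $Y',Y''$ are general smooth curves. Then
\[
\dv f=\sum e_j\,Y_j\cdot Y=\sum e_j\dv(\psi|_{Y_j})+\dv(\phi|_{Y'})-\dv(\phi|_{Y''}),
\]
and the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{chunk}
Let $F\subset K$ be a subfield and $\Xi\subset\mathbb A^2_K$ a curve.
\begin{enumerate}
\item Let $B\subset F^*$ be infinite, with $s-t\in B$ and $s/t\in B$ for all $(s,t)\in B^2\setminus\Xi$. Then $B$ differs by a finite set from a subfield of $F$. This subfield contains every $t\in B$ such that $\Xi$ contains neither $\mathbb A^1\times\{t\}$ nor $\{t\}\times\mathbb A^1$.
\item Let $d$ be a $K$-valued function on a cofinite subset of $F$ that satisfies the rules for differentiating $s-t$ and $s/t$ when $(s,t)\notin\Xi$. Then $d$ agrees with a derivation outside a finite set.
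\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $\approx$ for equality up to finite sets, and consider the groups
\[
G_+=\{x\in F\mid B+x\approx B\},\qquad G_\times=\{x\in F^*\mid xB\approx B\}.
\]
For $t$ as in the statement, $t-B$ and $B-t$ are contained in $B$ up to finite sets. As $b\mapsto t-b$ is an involution, $t-B\approx B$, that is, $-B\approx B-t$. As $b\mapsto-b$ is an involution too, it follows that $B\approx-B\approx B-t$. So $t\in G_+$. Conversely, let $x\in G_+$. Unless $\Xi$ contains the line $\{(x+b,b)\}$, we get $x=(x+b)-b\in B$ for a suitable $b$. Hence $B\approx G_+$. In the same way $B\approx G_\times$.

Two infinite subgroups that agree up to a finite set are equal. So $yG_+=G_+$ for all $y\in G_\times$. If $0\neq x\in G_+$, the infinite subset $xG_\times$ of $G_+$ meets $G_\times$, and hence $x\in G_\times$. It follows that $G_+$ is a field.

(2) For $x\in F$ and $b,b'$ outside a curve, we have
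\[
d(x+b)-d(x+b')=d(b-b')=d(b)-d(b').
\]
So $d(x+b)-d(b)$ has the same value $d'(x)$ for almost all $b$. The function $d'$ is additive, and it equals $d$ outside a finite set. It satisfies the Leibniz rule outside a curve, hence everywhere by biadditivity.
\end{proof}

\subsection{Triangles}
A \emph{triangle} $\tau$ in a collection of smooth curves consists of three members $C_a,C_b,C_c$ and a point $p$ at which they meet pairwise transversally. Choose nonzero tangent vectors to the three curves at $p$ with $t_a+t_b+t_c=0$, and put
\[
\ell_\tau(\eta)=\eta_a(t_a)+\eta_b(t_b)+\eta_c(t_c),\qquad\eta\in H .
\]
Then $\ell_\tau(\eta)=0$ if and only if the three curves remain concurrent at $p$ to first order.

Over an \'etale neighbourhood in $\cV$, the point $p$ extends to pairwise intersection points $p_{ab},p_{bc},p_{ca}$. The divisors
\[
p_{ab}-p_{ca}\ \text{ on }C_a,\qquad p_{bc}-p_{ab}\ \text{ on }C_b,\qquad p_{ca}-p_{bc}\ \text{ on }C_c
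\]
define a section $\nu_\tau$ of $\cJ$ that vanishes at the base point. The sum of these divisors is the zero cycle on $S$.

\begin{lemma}\label{triangle}
The derivative $H\to H^\vee$ of $\nu_\tau$ is the quadratic form $a_\tau\ell_\tau^2$, where $a_\tau=1/\sigma(t_b,t_a)$.
\end{lemma}
\begin{proof}
Let $\xi_{ab},\xi_{bc},\xi_{ca}$ be the velocities of the three points in the direction $\eta$. Then $\xi_{ab}-\xi_{ca}=\mu t_a$ for some $\mu$. We have $\sigma(t_b,\xi_{ab})=\eta_b(t_b)$ and $\sigma(t_b,\xi_{ca})=-\eta_a(t_a)-\eta_c(t_c)$. So $\mu=a_\tau\ell_\tau(\eta)$. Since $\sigma(t_b,t_a)=\sigma(t_c,t_b)=\sigma(t_a,t_c)$, the same $\mu$ occurs on $C_b$ and $C_c$. The derivative therefore pairs with $\eta'$ to give $\mu\,\ell_\tau(\eta')$.
\end{proof}

\subsection{Every collection can be made rigid}
A \emph{flex} of a collection is a vector $\eta$ with $\ell_\tau(\eta)=0$ for all its triangles. As $\cV$ is defined over $k$, each $\delta\in\Der_k(K)$ gives a flex $\eta^\delta$. We call the collection \emph{rigid} if it has no other flexes.

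\begin{proposition}\label{rigid}
Every finite collection of smooth irreducible curves on $S$ is contained in a finite rigid collection.
\end{proposition}
\begin{proof}
For each given curve $C$, choose more than $\deg\omega_C$ points on it, and two members of $|L|$ forming a triangle with $C$ at each of these points. The restriction of a flex to $C$ is determined by its restriction to these members. So we may assume that all given curves lie in $|L|=\PP(V)$, where $V=H^0(S,L)$ has dimension $g+1\ge4$.

\smallskip
\emph{Step 1: ruler constructions.}
Call a point of $\PP(V)$ \emph{good} if it is a smooth curve. Call a line \emph{good} if the pencil has a finite reduced base scheme. A general line through a good point is good.

Let $A$, $B$ and $A+B$ be three good points on a good line, and let a flex move them by $\dot A,\dot B,\dot C\in V$. The three curves form a triangle at each base point. So $\dot C-\dot A-\dot B$ vanishes on the base scheme, and by the Koszul complex it lies in $\langle A,B\rangle$. Thus the three points remain collinear over $K[\epsilon]$.

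A \emph{ruler step} takes four good points spanning two distinct coplanar good lines, and produces their intersection, which is required to be good. By the above, a flex at the new point is obtained from the flex at the four old points by performing the same step over $K[\epsilon]$.

For a basis $v_0,\dots,v_g$ of $V$, the \emph{frame} consists of the points $v_i$ and $v_0+v_i$. Write $[t]=v_0+tv_1$. Starting from the frame, fixed finite sequences of intersections of lines produce, for general values of the parameters,
\begin{itemize}
\item the points $[s-t]$ and $[s/t]$ from $[s]$ and $[t]$;
\item the point $v_0+\sum t_iv_i$ from $[t_1],\dots,[t_g]$.
\end{itemize}
The first are von Staudt's constructions in the plane $\langle v_0,v_1,v_2\rangle$. For the second, one projects $[t_i]$ from $v_i-v_1$ to the line $\langle v_0,v_i\rangle$ and completes parallelograms.

The group $\mathrm{PGL}(V)$ is transitive on points and on lines. So we can fix a general basis for which the frame and the lines $\langle v_0,v_i\rangle$ are good, and these constructions consist of ruler steps for all parameters outside a proper closed subset. For the first two constructions, let $\Xi$ be a curve containing this subset and the diagonal.

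\smallskip
\emph{Step 2: finite generation.}
Choose $m$ such that the space $I_m$ of forms of degree $m$ vanishing on $S\subset\PP(V^\vee)$ generates the ideal of $S$ in large degrees. Choose a finite set $Q\subset S(K)$ such that every form of degree $m$ vanishing on $Q$ lies in $I_m$. Let $F\subset K$ be a finitely generated field over which $Q$ and the given curves are defined in our basis. Let $\cK$ be the countable set of good $F$-points of $\PP(V)$.

Let $\cK_0\subset\cK$ be a finite set containing the following points:
\begin{itemize}
\item the frame and the given curves;
\item the points $[t]$, where $t$ runs through a set of nonzero generators of $F$, shifted by integers so that $[t]$ is good and $\Xi$ contains neither $\mathbb A^1\times\{t\}$ nor $\{t\}\times\mathbb A^1$;
\item good points $[s]$ and $[-Ns]$, for positive integers $s,N$ such that $(-js,s)\notin\Xi$ for all $j\ge N$.
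\end{itemize}
Let $B$ be the set of $t\in F^*$ such that $[t]$ can be reached from $\cK_0$ by ruler steps. It is infinite by the last item, so it is cofinite in $F$ by Lemma \ref{chunk}(1). Hence we reach all $F$-points of a dense open subset of $\PP(V)$. Every point of $\cK$ is the intersection of two good lines, each through two such points. So we reach all of $\cK$.

Write $\cK$ as the union of finite sets $\cK_0\subset\cK_1\subset\cdots$, each obtained from the previous one by a ruler step. Their spaces of flexes form a decreasing chain of subspaces of the finite-dimensional space of flexes of $\cK_0$. The chain stabilizes at the space of flexes of $\cK$. It remains to show that every flex $\eta$ of $\cK$ has the form $\eta^\delta$.

\smallskip
\emph{Step 3: flexes are semilinear.}
The point $v_0+v_i$ stays on the line through $v_0$ and $v_i$. So $\eta$ agrees on the frame with the motion induced by some $a\in\mathfrak{gl}(V)$. The difference $\eta-a$ fixes the frame and still preserves collinearity on good lines. It therefore moves a good point $[t]$ to $[t+\epsilon d(t)]$ for some function $d$.

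By Step 1 and Lemma \ref{chunk}(2), $d$ agrees with a derivation $F\to K$ outside a finite set. Extend this to a derivation $d$ of $K$, and put
\[
\fD\Bigl(\sum t_iv_i\Bigr)=\sum d(t_i)v_i+a\Bigl(\sum t_iv_i\Bigr).
\]
The constructions of Steps 1 and 2 show that $\eta$ moves every $A\in\cK$ to $A+\epsilon\fD A$.

\smallskip
\emph{Step 4: the operator $\fD$ preserves $S$.}
Extend $\fD$ to a derivation of $\operatorname{Sym}V$ over $d$. Let $q\in Q$, and let $V_q\subset V$ be the space of sections vanishing at $q$. Three general $F$-points of $\PP(V_q)$ form a triangle at $q$. Fixing two of them, we find $\xi\in T_qS$ such that
\[
(\fD C)(q)+\partial_\xi C=0
\]
for a general $F$-point $C$ of $V_q$. Both terms are $K$-linear in $C\in V_q$, so the identity holds on all of $V_q$.

Now let $G\in I_m$, and choose $x_0\in V\setminus V_q$. Write $G=x_0^{m-1}C+G'$, with $C\in V_q$ and $G'$ in the square of the ideal generated by $V_q$. The differential of $C$ vanishes on $T_qS$, so $(\fD C)(q)=0$, and hence $(\fD G)(q)=0$. By the choice of $Q$, we get $\fD I_m\subset I_m$.

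Thus $d$ extends to $\cO_{S_K}$, and by \eqref{KS} it is an element $\delta$ of $\Der_k(K)$. The natural action of $\delta$ on $V=H^0(S_k,L)\otimes_kK$ also preserves $I_m$. So $\fD-\delta$ is a linear map that induces a vector field on $S$. This vector field is zero, and $S$ is irreducible and spans $\PP(V^\vee)$. Hence $\fD-\delta$ is a scalar, and $\eta=\eta^\delta$.
\end{proof}

\section{Lagrangian branches in powers of $S$}

For signs $\varepsilon_1,\dots,\varepsilon_m$, we regard $S^m$ as a symplectic family with $c(x)=\sum\varepsilon_i[x_i]$.

\begin{theorem}\label{points}
Every point $x\in S^m(\CC)$ with $c(x)=0$ is flexible.
\end{theorem}

In the rest of the section we prove this theorem. Let $K$ be the algebraic closure of $k(x)$. We work over $K$ and identify $\Der_k(K)$ with $D=D_x$.

\subsection{The equations}
Let $C_0\subset S$ be a rational curve over $k$, let $p_0\in C_0(k)$ be a smooth point, and put $e=\sum\varepsilon_i$. The group $\CH_0(S_K)$ is torsion-free by Roitman's theorem, and it injects into $\CH_0(S_\CC)$. So Lemma \ref{smooth} gives functions $f_j$ on smooth curves $C_j$, $j\ge1$, with
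\begin{equation}\label{relation}
\sum\varepsilon_ix_i-e\,p_0=\sum_j\dv f_j .
\end{equation}

Choose a general $A_i\in|L|$ through each $x_i$, and put $\Lambda_\infty=\bigoplus T_{x_i}A_i$. Every isotropic subspace of $\bigoplus T_{x_i}S$ meets some direct sum of coordinate lines trivially. Hence $\Lambda_\infty\cap D=0$. We also choose the following general members of $|L|$:
\begin{itemize}
\item a curve $G_p$ through $p$, for each point $p$ among the $x_i$, $p_0$ and the supports of the $\dv f_j$;
\item a curve $P$, and a member $P_i$ of the pencil $\langle A_i,P\rangle$ for each $i$;
\item two curves $B_i,B_i'$ through each $x_i$, and a member $B_{ij}$ of the pencil $\langle A_i,A_j\rangle$ for each $i<j$.
\end{itemize}
By Proposition \ref{rigid}, the curves $C_j$ with $j\ge1$ and $G_p,P,P_i,B_i,B_i',B_{ij}$ lie in a finite rigid collection. We then add $A_1,\dots,A_m$ as new members, and form $\cV$, $\cJ$ and $H$ for the resulting collection.

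Let $\cZ$ be the smooth $k$-variety parametrizing a point of $\cV$, a point $x_i$ on each $A_i$, and the finitely many transversal intersection points used below. Our data define a $K$-point $u$ of $\cZ$. Write $C\cdot G_p$ for the intersection point that extends $p$. Define a section $\nu_0$ of $\cJ$ over $\cZ$ by the divisors
\begin{align*}
&\textstyle\sum_p\operatorname{ord}_p(f_j)\,C_j\cdot G_p&&\text{on }C_j,\\
&\varepsilon_i\,(x_i-A_i\cdot G_{x_i})&&\text{on }A_i,\\
&\textstyle\sum_{i:\,x_i=p}\varepsilon_i\,A_i\cdot G_p-\sum_j\operatorname{ord}_p(f_j)\,C_j\cdot G_p-e_p\,C_0\cdot G_p&&\text{on }G_p,
\end{align*}
where $e_{p_0}=e$ and $e_p=0$ otherwise. By \eqref{relation}, these divisors have degree zero and $\nu_0(u)=0$. Their sum on $S$ is $\sum\varepsilon_ix_i$ minus $e$ times a point of $C_0$.

For integers $w=(w_\tau)$ indexed by the triangles of the collection, put
\[
\nu_w=\nu_0+\sum w_\tau\nu_\tau,\qquad U_w=\{\nu_w=0\}\subset\cZ .
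\]
This is a $k$-scheme through $u$. The maps $\nu_w\colon\cZ\to\cJ$ and $\cZ\to S^m$ induce the same map to $\overline{\CH}_0$. In particular, $c=0$ on $U_w$.

\subsection{The tangent space}
Choose $\Lambda_0\in\LG_D$ complementary to $\Lambda_\infty$. The preimage of $\Lambda_0$ in $T_u\cZ$ maps isomorphically onto $H$. So $T_u\cZ=H\oplus\Lambda_\infty$, and the map to $T_xS^m$ has the form
\[
(\eta,t)\mapsto q(\eta)+t,\qquad q\colon H\to\Lambda_0 .
\]
The forms on $\cJ$ and on $S^m$ have the same pull-back to $\cZ$. By \eqref{form}, the vertical derivative of $\nu_w$ is therefore
\begin{equation}\label{derivative}
(\eta,t)\mapsto\Phi_w(\eta,\,\cdot\,)+\Omega\bigl(t,q(\,\cdot\,)\bigr)\in H^\vee,
\end{equation}
where $\Phi_w$ is a \emph{symmetric} bilinear form on $H$. By Lemma \ref{triangle},
\[
\Phi_w=\Phi_0+\sum w_\tau a_\tau\ell_\tau^2 .
\]

For $\delta\in D$ we have $\delta(u)=(\eta^\delta,0)$ and $q(\eta^\delta)=\delta$. We may thus regard $D$ as a subspace of $H$. Since $U_w$ is defined over $k$, this subspace lies in the kernel of $\Phi_w$. Let $\bar\Phi_w$ be the induced form on $\bar H=H/D$, and let $\bar q\colon\bar H\to\Lambda_0/D$ be the induced map.

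\begin{lemma}\label{transversal}
If $\bar\Phi_w$ is nondegenerate, then $U_w$ is a branch near $u$. Its tangent space modulo $D$ is the graph of
\[
-\bar q\,\bar\Phi_w^{-1}\bar q^{\,\vee}\colon\ \Lambda_\infty\cap D^\perp=(\Lambda_0/D)^\vee\longrightarrow\Lambda_0/D .
\]
\end{lemma}
\begin{proof}
The vector $(\eta,t)$ is in the kernel of \eqref{derivative} if and only if $t\in D^\perp$ and $\eta\equiv-\bar\Phi_w^{-1}\bar q^{\,\vee}t$ modulo $D$. This kernel has dimension $m$. Since $U_w$ is cut out by $\dim H$ equations in a smooth variety of dimension $\dim H+m$, it is smooth of dimension $m$ at $u$. If a vector in the kernel maps to zero in $T_xS^m$, then $t=0$, so $\eta\in D$, and then $\eta=q(\eta)=0$.
\end{proof}

\subsection{The choice of the weights}
Let $\cT_1$ consist of the triangles of the rigid collection and of the triangles $(A_i,P,P_i)$ at the base points of these pencils. Let $H_1\subset H$ be the common kernel of the corresponding forms $\ell_\tau$. By rigidity and Step 1 of Proposition \ref{rigid}, an element of $H_1$ is a vector $\eta^\delta$ plus a motion $A_i\mapsto A_i+\epsilon s_iP$ of the curves $A_i$. Here $\delta$ is determined by the motion of the $B_i$ and $B_i'$. So $s_1,\dots,s_m$ are coordinates on $\bar H_1=H_1/D$. As $P$ contains no $x_i$, the map $\bar q\colon\bar H_1\to\Lambda_0/D$ is surjective.

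Let $\cT_2$ consist of the triangles $(A_i,B_i,B_i')$ at $x_i$, and of one triangle $(A_i,A_j,B_{ij})$ for each $i<j$. Since $P$ is general, the corresponding forms on $\bar H_1$ are nonzero multiples of $s_i$, and combinations of $s_i$ and $s_j$ with both coefficients nonzero. Their squares span all quadratic forms on $\bar H_1$.

Allow the weights to take values in $K$ for a moment. We can choose the weights on $\cT_2$ so that $\bar\Phi_w$ restricts to any prescribed nondegenerate form $\Psi$ on $\bar H_1$. Choose triangles in $\cT_1$ whose forms are a basis of the annihilator of $H_1$. Give them a common weight $\lambda$, and give all remaining triangles weight zero. For general $\lambda$ the form $\bar\Phi_w$ is nondegenerate, and inverting it in block form shows that
\[
\lim_{\lambda\to\infty}\bar q\,\bar\Phi_w^{-1}\bar q^{\,\vee}=(\bar q|_{\bar H_1})\,\Psi^{-1}(\bar q|_{\bar H_1})^\vee .
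\]
As $\Psi$ varies, these limits are dense among the symmetric maps $(\Lambda_0/D)^\vee\to\Lambda_0/D$. Hence the rational map $w\mapsto\bar q\,\bar\Phi_w^{-1}\bar q^{\,\vee}$ is dominant.

Integral weights are Zariski dense, and graphs of symmetric maps form a dense open subset of $\LG_D$. Theorem \ref{points} now follows from Lemma \ref{transversal}.\qed

\section{Sheaves and the filtration}

\subsection{Relations between sheaves}

\begin{lemma}\label{hecke}
Let $\varphi\colon A\to B$ be a map of simple twisted sheaves with $\Ext^{>0}(A,B)=0$. Suppose that either $\varphi$ is surjective with nonzero kernel $G$, or $\varphi$ is injective with cokernel $G$ a twisted line bundle on a smooth irreducible curve. Then $G$ is simple. The deformations of $(A,B,\varphi)$, with $\varphi$ taken up to scalars, give a reduction from $M_G$ to $M_A\times M_B^-$ in the first case, and to $M_A^-\times M_B$ in the second.
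\end{lemma}
\begin{proof}
By Serre duality, $\Hom(B,A)=\Ext^1(B,A)=0$. So $\Hom(G,A)=\CC$ in the first case and $\Hom(B,G)=\CC$ in the second. In both cases $G$ is simple.

\'Etale locally on $M_A\times M_B$, the deformations form an open subset $Z$ of a projective bundle of relative dimension $\chi(A,B)-1$. The maps $c$ agree on $Z$. The dimension condition follows from $\chi(G,G)=\chi(A,A)+\chi(B,B)-2\chi(A,B)$.

A tangent vector of $Z$ that maps to zero in $M_G$ lies in the radical of $\Omega$, so it is tangent to the projective fibre. On that fibre the differential is the composition
\[
\Hom(A,B)/\CC\varphi\to\Hom(G,B)\to\Ext^1(G,G)
\]
in the first case, and the analogous composition through $\Hom(A,G)$ in the second. The first arrow is injective because $A$ and $B$ are simple. The second is injective by the computation of $\Hom(G,A)$ or $\Hom(B,G)$. So $Z\to M_G$ is unramified at the given point.
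\end{proof}

\begin{theorem}\label{sheaves}
Let $E_1,\dots,E_s$ be simple $\alpha$-twisted sheaves, pure of positive dimension, and let $\varepsilon_i$ be signs with
\[
\sum\varepsilon_i\rk E_i=0,\qquad\sum\varepsilon_i\,c(E_i)=0 .
\]
Then $(E_1,\dots,E_s)$ is a flexible point of $\prod M_{E_i}^{\varepsilon_i}$.
\end{theorem}
\begin{proof}
We reduce to Theorem \ref{points} by repeated use of Lemma \ref{reduction}. All choices are made over the algebraic closure $K$ of the residue field of the given point.

There are simple twisted vector bundles over $k$ of arbitrarily large rank. Indeed, a twisted bundle $A_0$ of minimal positive rank is simple. For $N\gg0$, let $A$ be the kernel of the evaluation map
\[
\Hom(A_0(-N),A_0)\otimes A_0(-N)\to A_0 .
\]
Since $\Ext^1(A_0,A_0(-N))=0$, an endomorphism of $A$ extends to the source of this map. It induces a scalar on $A_0$, and so it is that scalar.

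Fix such an $A$ of large rank. The diagonal of $M_A$ gives a reduction from $\prod M_{E_i}^{\varepsilon_i}\times M_A\times M_A^-$ to $\prod M_{E_i}^{\varepsilon_i}$. For $N\gg0$, a general map $A(-N)\to E_i$ is surjective, because $\rk A$ is large. Its kernel is locally free, because $E_i$ has depth at least one. Twisting by $L$ is an isomorphism of families. So, by Lemma \ref{hecke}, we may replace $E_i$ and the copy of $A$ of opposite sign by this kernel, and then continue with the kernel in place of $A$.

After all $E_i$ have been absorbed, we are left with a point $(G_1,G_2)$ of $M_{G_1}^-\times M_{G_2}$, where $G_1,G_2$ are simple bundles. They have equal rank by the hypothesis on the ranks. For $N\gg0$, a general map $G_1(-N)\to G_2$ is injective, and its cokernel is a twisted line bundle $G$ on a smooth ample curve $C$ of genus $g$. By Lemma \ref{hecke}, it suffices to show that $G$ is a flexible point of $M_G$.

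The pairs $(C,G)$ form a smooth space of dimension $2g$, which is open in $M_G$. The map $G\mapsto G^{\otimes r}$, with tensor power taken on $C$, is an \'etale map to the relative Picard scheme of $|C|$, and it multiplies $c$ by $r$. Flexibility is unaffected by \'etale maps and by rescaling $c$. So we may assume that $G$ is untwisted.

Write $G=\cO_C(\sum_{j=1}^m\varepsilon'_jx_j)$ with signs $\varepsilon'_j$, distinct points $x_j$ and $m>2g-2$. Consider the $(g+m)$-dimensional variety of smooth curves in $|C|$ with $m$ marked points. No nonzero section of $\omega_C$ vanishes at all the $x_j$. Hence, at the given point, this variety is unramified over $S^m$ and smooth over the relative Picard scheme. It is therefore a reduction, and Theorem \ref{points} applies.
\end{proof}

\subsection{The relation $R$}

\begin{proof}[Proof of Theorem \ref{main1}]
If $M$ parametrizes zero-dimensional sheaves, then $M\cong S$ and we use Theorem \ref{points}. Otherwise $R=c^{-1}(0)\subset M\times M^-$ by Section \ref{modsheaves}, and we use Theorem \ref{sheaves}. A branch through the $k$-generic point of a component of $R$ shows that this component has dimension at least $2n$. It is isotropic, hence Lagrangian.
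\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) Let $(x,y)\in R$, and suppose that $k(x)$ and $k(y)$ have the same algebraic closure. Then $D=D_{(x,y)}$ injects into both $T_xM$ and $T_yM$. It is thus the graph of an isometry between two subspaces. By Witt's theorem, this extends to a symplectic isomorphism $T_xM\to T_yM$. So the graphs of isomorphisms form a nonempty open subset of $\LG_D$. A branch with such a tangent space is, after shrinking, a local equivalence. For $k$-points we have $D=0$, which gives the density statement. The converse holds by definition.

(2) Let $x$ be a $k$-generic point of an irreducible $k$-subvariety $Y$, so that $D=D_{(x,x)}$ is the diagonal of $T_xY$. A general $\Lambda\in\LG_D$ is the graph of an isomorphism and meets the diagonal of $T_xM$ exactly in $D$. Take a branch $(U,u)$ with such a tangent space. Its fixed locus has tangent space of dimension $\dim Y$ at $u$. It contains the $k$-closure of $u$, which dominates $Y$. So this closure is a component of the fixed locus.

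Conversely, a connected local equivalence $U$ dominates a component $R_0$ of $R$. The induced map from $U$ to the normalization $R_0^\nu$ is dominant and unramified, hence \'etale. So each component of the fixed locus in $U$ dominates a component of the preimage of the diagonal in $R_0^\nu$. The latter is defined over $k$.
\end{proof}

\subsection{The universal filtration}
In this subsection all sheaves have positive-dimensional support. For a point $E$ of a $2n$-dimensional moduli space, put
\[
\rho(E)=n-\dim O_E\ge0 .
\]
Let $z=(\rk,c)\colon K_0(S,\alpha)\to\ZZ\oplus\overline{\CH}_0$.

\begin{proposition}\label{subadditive}
Let $E_j$ be points of moduli spaces $M_j$ of dimension $2n_j$, for $0\le j\le s$, such that $z(E_0)=\sum_{j\ge1}\pm z(E_j)$. Then $E_0$ lies on a subvariety of $O_{E_0}$ of dimension at least $n_0-\sum_{j\ge1}\rho(E_j)$.
\end{proposition}
\begin{proof}
For $j\ge1$, let $O_j$ be a component of $O_{E_j}$ of maximal dimension, and let $K_j\supset k$ be its smallest algebraically closed field of definition. For every $y\in O_j$, the variety $O_j$ is a component of the orbit of $y$. So $K_j$ is algebraic over a subfield of $k(y)$.

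Spread $O_j$ out to a family over a $k$-variety whose function field has algebraic closure $K_j$. By the previous remark, the total space is generically finite onto its image in $M_j$, hence generically unramified over $M_j$. Choose a smooth point $y_j\in O_j(K_j)$ in the unramified locus. Then a derivation $\delta$ with $\delta(y_j)\in T_{y_j}O_j$ vanishes on $K_j$.

Put $x=(E_0,y_1,\dots,y_s)$ and $I=0\oplus\bigoplus T_{y_j}O_j$. The subspace $I$ is isotropic, and we have just seen that $I\cap D_x=0$. By Theorem \ref{sheaves} and \eqref{avoid}, there is a branch $U$ through $x$ whose tangent space meets $I$ trivially. At the given point, the preimage of $M_0\times\prod O_j$ in $U$ has dimension at least
\[
\sum_{j\ge0}n_j-\sum_{j\ge1}\bigl(n_j+\rho(E_j)\bigr)=n_0-\sum_{j\ge1}\rho(E_j).
\]
It is unramified over $M_0$ at this point, and its image lies in $O_{E_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
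Let $\rS_i$ be the set of classes $\gamma\in K_0(S,\alpha)$ such that $z(\gamma)=\sum\pm z(E_j)$ for points $E_j$ of moduli spaces with $\sum\rho(E_j)\le i$. Clearly $\rS_i\pm\rS_j\subset\rS_{i+j}$. By Proposition \ref{subadditive}, $[E]\in\rS_i$ if and only if $\rho(E)\le i$.

Finally, apply the proposition with $s=1$ and $E_1=E$, taking for $E_0$ a very general point of a given component of $O_E$. This shows that the component has dimension $\dim O_E$.
\end{proof}

\end{document}
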